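# Homogenization of Maxwell's Equations in Random Wire Media: Plasma Oscillations, Landau Damping and Ohm's Law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Maxwell's equations outside a Poisson system of thin, perfectly conducting wires, which may be curved, branched, closed or unbounded. We prove that the fields converge, on the scale of the plasma wavelength, to the solution of Maxwell's equations coupled to a continuum of transmission lines. For straight wires with uniformly distributed directions, the limit is the linearized Vlasov–Maxwell system of an ultrarelativistic plasma, and we obtain a rate of convergence. For wires with random kinks, the limit contains a linear Boltzmann equation. Although the microscopic system has no losses, this limit absorbs all electromagnetic waves, and it reduces to Ohm's law when the kinks are frequent.

## 1 Introduction

This paper is concerned with Maxwell's equations in the exterior of many thin perfect conductors,
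$$
\partial_tE_N=\operatorname{curl}H_N,\quad \partial_tH_N=-\operatorname{curl}E_N\quad\text{in }\Omega_N,\qquad E_N\times n=0\quad\text{on }\partial\Omega_N. \tag{1.1}
$$
The axes of the conductors form a Poisson process $\Pi_N$ with intensity $NM$. Here $M$ is a measure on a set $\Gamma$ of curves or networks of curves, which we call wires. We write $d_\gamma$ for the distance to the wire $\gamma$ and set
$$
W_r=\bigcup_{\gamma\in\Pi_N}\{d_\gamma\le r\},\qquad \Omega_N=\mathbb R^3\setminus W_a .
$$
Thus $a$ is the radius of the conductors, and their length per unit volume is of order $N$. Our aim is to find the macroscopic equations for such a medium when its volume fraction tends to zero.

### 1.1 Wire Media and the Plasma Frequency

To leading order, a thin wire has inductance $\mathcal L=\frac1{2\pi}\log\frac1a$ and capacity $1/\mathcal L$ per unit length. We keep the capacity density
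$$
\kappa=\frac N{\mathcal L}=\frac{2\pi N}{\log(1/a)} \tag{1.2}
$$
fixed and let $N\to\infty$. For a homogeneous medium this is only a choice of the unit of length, since the scale invariant quantity $Na^2=Ne^{-4\pi N/\kappa}$ takes every sufficiently small positive value.

The idea that wires imitate a plasma with plasma frequency of order $\sqrt\kappa$ is old (cf. [Rot62]). It became one of the foundations of the theory of metamaterials through the work of Pendry, Holden, Stewart and Youngs [PHSY96]. Belov et al. [Bel03] found that the effective law for parallel wires is nonlocal even at very large wavelengths. Formal theories for periodic arrays with several directions were given in [SF05] and [MS09], and the latter already uses a current and an additional potential on the wires as unknowns. We also mention [HFS12] for an analogy with charge transport and [LS96] for an effective medium theory of randomly placed sticks.

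The rigorous theory covers much less. For parallel wires and fields independent of the axial variable, the problem is scalar (cf. [FB97]), and $\kappa$ is the capacity term of [RT75], [CM82] and [MK06]. The result closest to ours is due to Bouchitté and Felbacq [BF06]. They derived a nonlocal law for the time-harmonic Maxwell system in a periodic array of parallel, highly conducting rods (see also [BB12]). A single thin wire is studied in [Cla09], and slender obstacles in Stokes flow in [HH26]. To our knowledge, the homogenization of (1.1) has remained open both for randomly oriented and for randomly curved wires.

The scalar theory does not apply to these problems. The energy controls no derivative of the fields, and a wire constrains only the component of $E_N$ along its axis. Moreover, a positive part of the energy concentrates near the wires and travels along them.

### 1.2 Main Results

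We parametrize each wire by arc length $s$. Let $\Sigma$ be the set of pairs $(\gamma,s)$, with the measure $ds\,dM$, and define
$$
\mathcal T\colon L^2(\mathbb R^3;\mathbb R^3)\to L^2(\Sigma),\qquad (\mathcal TE)(\gamma,s)=E(\gamma(s))\cdot\gamma'(s).
$$
The limit system contains a potential $V$ and a rescaled current $I$, both functions on $\Sigma$:
$$
\begin{aligned}
\partial_tE&=\operatorname{curl}H-\kappa\mathcal T^*I, &\qquad \partial_tH&=-\operatorname{curl}E,\\
\partial_tV&=-\partial_sI, &\partial_tI&=\mathcal TE-\partial_sV .
\end{aligned}\tag{1.3}
$$
At a branch point, $V$ is continuous and $I$ satisfies Kirchhoff's law. In particular, $I=0$ at a free end.

The assumptions on $M$ are stated at the beginning of Section 2. They require that the wires are locally bi-Lipschitz and not arbitrarily short, and that their mean length density is bounded. We need neither stationarity nor any moment bound on the bi-Lipschitz constants. Throughout the paper, $\delta=N^{-3}$, and fields on $\Omega_N$ are extended by zero.

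**Theorem 1.1.** *Assume (1.2) and Conditions 2.1 and 2.2, and let $E_0,H_0\in L^2(\mathbb R^3;\mathbb R^3)$. Let $(E_N,H_N)$ solve (1.1) with initial datum $(E_0,H_0)|_{\Omega_N}$, and let $(E,H,V,I)$ solve (1.3) with initial datum $(E_0,H_0,0,0)$. Then, for all $T>0$,*
$$
\sup_{0\le t\le T}\|(E_N,H_N)(t)-(E,H)(t)\|_{L^2(\mathbb R^3\setminus W_\delta)}\to0 \tag{1.4}
$$
*in probability. Moreover, for all $t\geq0$, in probability,*
$$
\int_{W_\delta}|E_N(t)|^2+|H_N(t)|^2\,dx\to\kappa\int_\Sigma V(t)^2+I(t)^2\,ds\,dM. \tag{1.5}
$$

The volume fraction of $W_\delta$ is $O(N^{-5})$. Hence the fields also converge in probability weakly in $L^2(\mathbb R^3)$ and strongly in $L^q_{\rm loc}(\mathbb R^3)$ for $q<2$. By (1.5), strong convergence in $L^2(\mathbb R^3)$ fails whenever the wires are excited.

The basic example consists of straight lines $\gamma(s)=y+sp$. Here $p$ is distributed according to a probability measure $\nu$ on $\mathbb S^2$, and $y$ according to the Lebesgue measure on $p^\perp$. In this case we obtain an error estimate.

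**Theorem 1.2.** *For straight wires with any distribution of directions, and for $E_0,H_0\in C_c^\infty$, there is a constant $C$, depending only on $\kappa$, $T$ and the data, such that for large $N$*
$$
\mathbb E\sup_{0\le t\le T}\|(E_N,H_N)(t)-(E,H)(t)\|^2_{L^2(\mathbb R^3\setminus W_\delta)}\le C\,\frac{\log N}N .
$$

### 1.3 Kinetic Equations and Ohm's Law

For straight wires, $V$ and $I$ are functions of $(t,x,p)$, and $\partial_s=p\cdot\nabla_x$. Eliminating them for fields proportional to $e^{i(k\cdot x-\omega t)}$, $\operatorname{Im}\omega>0$, gives the permittivity
$$
\varepsilon(\omega,k)=1-\kappa\int\frac{p\otimes p}{\omega^2-(p\cdot k)^2}\,d\nu(p).
$$
For a Dirac mass $\nu$, this is the formula of [Bel03]. For the uniform distribution, the plasma frequency is $\sqrt{\kappa/3}$, and the longitudinal part of $\varepsilon$ is
$$
1+\frac{\kappa}{|k|^2}\Big(1-\frac{\omega}{2|k|}\log\frac{\omega+|k|}{\omega-|k|}\Big).
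$$
This is Silin's dielectric function of an ultrarelativistic plasma [Sil60]. It describes screening on the length $\kappa^{-1/2}$ at $\omega=0$. For real $|\omega|<|k|$ it has the imaginary part $\pi\kappa\omega/(2|k|^3)$, which expresses Landau damping.

Bends in the wires act as collisions. By a *random flight with rate $\lambda\ge0$* we mean an infinite polygonal line whose direction is renewed, uniformly on $\mathbb S^2$, at rate $\lambda$ per unit length. The corresponding translation invariant measure $M$ of unit length density is constructed in Section 5. We write $\langle\cdot\rangle$ for the average over $p\in\mathbb S^2$.

**Theorem 1.3.** *Let the wires be random flights with rate $\lambda\ge0$.*

*(i) Theorem 1.1 applies, and the limit fields solve*
$$
\begin{gathered}
\partial_tE=\operatorname{curl}H-\kappa\langle pf\rangle,\qquad\partial_tH=-\operatorname{curl}E,\\
\partial_tf+p\cdot\nabla_xf=p\cdot E+\lambda(\langle f\rangle-f),\qquad f(0)=0 .
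\end{gathered}\tag{1.6}
$$

*(ii) If $\lambda>0$ and $E_0,H_0$ are divergence free, then $\|(E,H)(t)\|_{L^2(\mathbb R^3)}\to0$ as $t\to\infty$.*

*(iii) Let $\kappa=3\sigma\lambda$ with $\sigma>0$ fixed, and let $E_0,H_0\in C_c^\infty$. Let $(E^\sigma,H^\sigma)$ solve*
$$
\partial_tE^\sigma=\operatorname{curl}H^\sigma-\sigma E^\sigma,\qquad\partial_tH^\sigma=-\operatorname{curl}E^\sigma
$$
*with the same data. Then $\sup_{t\le T}\|(E,H)-(E^\sigma,H^\sigma)\|_{L^2}\le C\lambda^{-1/2}$, with $C$ independent of $\lambda$.*

Thus a tangle of perfect conductors behaves like a metal of finite conductivity, whose mean free path is the mean distance between two kinks.

### 1.4 Plan of the Paper

In Section 2, we state the assumptions and analyze a single wire. In Section 3, we add the contributions of all wires and prove Theorem 1.1. In Section 4, we quantify this argument for straight wires. Section 5 contains the proof of Theorem 1.3.

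## 2 The Fields of a Single Wire

Metric graphs are assumed to have compact, oriented edges, of which only finitely many meet any bounded set. The graphs and parametrizations below depend measurably on $\gamma$. Balls $B_r(x)$ are closed, $B_r=B_r(0)$, and $N$ is always large.

**Condition 2.1.** Every $\gamma\in\Gamma$ is a $1$-Lipschitz map from a connected metric graph $S_\gamma$ to $\mathbb R^3$, with $|\gamma'|=1$ almost everywhere. It is bi-Lipschitz on bounded sets, and preimages of bounded sets are bounded. The total length of $S_\gamma$ is at least $\ell_0>0$, where $\ell_0$ does not depend on $\gamma$.

**Condition 2.2.** For all measurable $h\ge0$, we have $\int_\Sigma h(\gamma(s))\,ds\,dM\le\int_{\mathbb R^3}h\,dx$.

Condition 2.2 implies $\|\mathcal T\|\le1$. It also implies that $\ell_R(\gamma):=|\gamma^{-1}(B_R)|$ is $M$-integrable.

For $r\le\min\{\ell_0,1/2\}$, every ball of radius $r$ in $S_\gamma$ has length at least $r$. Hence $d_\gamma(x)\le r$ implies $|\gamma^{-1}(B_{2r}(x))|\ge r$, and integration in $x$ yields
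$$
|\{x\in B_R:d_\gamma(x)\le r\}|\le Cr^2\ell_{R+1}(\gamma). \tag{2.1}
$$
Similarly, a wire which meets a compact set $K$ has length at least $r$ in $K+B_r$. Therefore
$$
M(\{\gamma:\gamma\text{ meets }K\})\le r^{-1}|K+B_r|. \tag{2.2}
$$
In particular, almost surely only finitely many wires meet each ball, and $\Omega_N$ is open.

### 2.1 Spaces and Operators

The operator $A_N(E,H)=(\operatorname{curl}H,-\operatorname{curl}E)$ with domain $H_0(\operatorname{curl};\Omega_N)\times H(\operatorname{curl};\Omega_N)$ is skew-adjoint in $L^2(\Omega_N;\mathbb R^6)$. Solutions of (1.1) are the orbits of the unitary group $e^{tA_N}$.

Let $H^1(S_\gamma)$ be the usual Sobolev space, whose elements are continuous at the vertices. Let $H^1_K(S_\gamma)$ consist of the edgewise $H^1$ functions with $I,\partial_sI\in L^2(S_\gamma)$ which satisfy Kirchhoff's law. This is the domain of the adjoint of $\partial_s$ on $H^1(S_\gamma)$. On the space $\mathcal X$ with norm
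$$
\|(E,H,V,I)\|^2=\|E\|_{L^2}^2+\|H\|_{L^2}^2+\kappa\|V\|_{L^2(\Sigma)}^2+\kappa\|I\|_{L^2(\Sigma)}^2,
$$
we define
$$
A(E,H,V,I)=(\operatorname{curl}H-\kappa\mathcal T^*I,\ -\operatorname{curl}E,\ -\partial_sI,\ \mathcal TE-\partial_sV).
$$
Its domain is given by $E,H\in H(\operatorname{curl};\mathbb R^3)$, $V(\gamma,\cdot)\in H^1(S_\gamma)$, $I(\gamma,\cdot)\in H^1_K(S_\gamma)$ and $\partial_sV,\partial_sI\in L^2(\Sigma)$. The terms containing $\mathcal T$ are a bounded skew-symmetric perturbation, so $A$ is skew-adjoint. Solutions of (1.3) are the orbits of $e^{tA}$.

**Definition 2.3.** A bounded measurable function $f$ on $\Sigma$ is *regular* if there is $R$ such that, for every $\gamma$, the set $K_\gamma=\{s:f(\gamma,s)\neq0\}$ satisfies $\gamma(K_\gamma)\subset B_R$ and
$$
|K_\gamma\cap\gamma^{-1}(B_r(x))|\le Rr\qquad\text{for all }x\in\mathbb R^3,\ r>0. \tag{2.3}
$$

By Condition 2.1, every bounded piece of a fixed wire satisfies (2.3) with some constant. Truncating, and discarding the wires for which this constant is large, we see that regular functions form a dense subspace of $L^2(\Sigma)$.

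Moreover, the elements of $D(A)$ with $E,H\in C_c^\infty$ and $V,\partial_sV,I,\partial_sI$ regular form a core. To see this, multiply $V$ and $I$ by $\chi(\gamma(s)/R)$, where $\chi$ is a smooth cutoff. Next, replace them by their piecewise affine interpolants on a fine subdivision of each edge. Finally, set them to zero on those wires where the required bounds exceed a large constant. Each step preserves the vertex conditions and converges in the graph norm by dominated convergence.

### 2.2 Potentials of Charges and Currents

Let $G(x)=1/(4\pi|x|)$, let $\rho_r$ be a standard radial mollifier supported in $B_r$, and set $G_r=G*\rho_r$. Then $G_r=G$ outside $B_r$, and $|\nabla^jG_r(x)|\le C\max\{r,|x|\}^{-1-j}$ for $j=0,1$.

We denote by $[f]_\gamma$ the image of the measure $f(\gamma,s)\,ds$ under $\gamma$. For compactly supported $I\in H^1_K(S_\gamma)$, integration by parts gives
$$
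\operatorname{div}[I\gamma']_\gamma=[\partial_sI]_\gamma. \tag{2.4}
$$
We define the truncated potential
$$
\Phi_\gamma[f]=\mathcal L^{-1}(G_a-G_\delta)*[f]_\gamma,
$$
which is smooth and supported in $\{d_\gamma\le\delta\}$. Norms of fields without a subscript are norms in $L^2(\mathbb R^3)$.

**Lemma 2.4.** *Let $f$ be regular. With a constant depending only on $\kappa$ and the number $R$ in Definition 2.3,*
$$
\mathcal L\|\nabla\Phi_\gamma[f]\|^2+\frac{\|\nabla G_\delta*[f]_\gamma\|^2}{\log N}\le C\int_{S_\gamma}f^2ds,\qquad|\nabla\Phi_\gamma[f]|\le\frac{C\|f\|_\infty}{\mathcal La}. \tag{2.5}
$$
*Moreover, for every $\gamma$, as $N\to\infty$,*
$$
\mathcal L\|\nabla\Phi_\gamma[f]\|^2\to\int_{S_\gamma}f^2ds,\qquad\mathcal L\|\operatorname{curl}\Phi_\gamma[f\gamma']\|^2\to\int_{S_\gamma}f^2ds. \tag{2.6}
$$

**Proof.** With $h=G*(\rho_a-\rho_\delta)*(\rho_a-\rho_\delta)$, we have
$$
\mathcal L\|\nabla\Phi_\gamma[f]\|^2=\mathcal L^{-1}\iint h(\gamma(s)-\gamma(s'))f(s)f(s')\,ds'\,ds,
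$$
and Newton's theorem gives
$$
|h-G\,1_{\{a<|x|<\delta\}}|\le Ca^{-1}1_{B_{2a}}+C\delta^{-1}1_{B_{2\delta}}.
$$
By (2.3), the integral of $|h(x-\gamma(\cdot))|$ over $K_\gamma$ is at most $C\mathcal L$, uniformly in $x$. The corresponding integral of $G*\rho_\delta*\rho_\delta$ is at most $C\log N$. Schur's test yields the first estimate in (2.5). The second follows from (2.3) and the bound on $\nabla G_r$.

For (2.6), fix $\gamma$. Since (2.5) applies on every bounded piece of this wire, we may assume by density that $f$ is smooth and compactly supported in the interior of the edges.

Let $s$ be an interior point of an edge at which $\gamma$ is differentiable with $|\gamma'(s)|=1$. By Condition 2.1, all $s'$ with $|\gamma(s')-\gamma(s)|\le2\delta$ lie on the same edge within distance $C\delta$ of $s$, once $N$ is large. For these points, $|\gamma(s')-\gamma(s)|=(1+o(1))|s'-s|$. Consequently,
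$$
\mathcal L^{-1}\int h(\gamma(s)-\gamma(s'))f(s')\,ds'=\frac{2\log(\delta/a)}{4\pi\mathcal L}f(s)+o(1)\to f(s).
$$
Dominated convergence gives the first limit.

We apply this limit to the components of $f\gamma'$ and use $\|\operatorname{curl}\Phi\|^2=\|\nabla\Phi\|^2-\|\operatorname{div}\Phi\|^2$. By (2.4),
$$
\|\operatorname{div}\Phi_\gamma[f\gamma']\|\le\mathcal L^{-1}\|G_a-G_\delta\|\,\|\partial_sf\|_{L^1}\le C\mathcal L^{-1}\delta^{1/2}.
$$
The second limit follows. ∎

### 2.3 Comparison with the Logarithmic Cutoff

The potentials $\Phi_\gamma$ satisfy explicit equations but no boundary condition. To impose the latter we use the logarithmic cutoff familiar from [CM82]. We set $w_\gamma=1$ where $d_\gamma\le2a$, $w_\gamma=0$ where $d_\gamma\ge\delta$, and
$$
w_\gamma=\frac{\log(\delta/d_\gamma)}{\log(\delta/2a)}\qquad\text{where }2a<d_\gamma<\delta .
$$
By (2.1) and the layer cake formula,
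$$
\int_{B_R}w_\gamma\le\frac{C\delta^2}{\mathcal L}\ell_{R+1}(\gamma),\qquad\mathcal L\int_{B_R}|\nabla w_\gamma|^2\le C\ell_{R+1}(\gamma). \tag{2.7}
$$
Since the wires need not be smooth, we compare $w_\gamma$ and $\Phi_\gamma$ through their energies.

**Lemma 2.5.** *For regular $f$, $\psi\in C_c^\infty(\mathbb R^3)$ and every $\gamma$,*
$$
\limsup_{N\to\infty}\mathcal L\|\nabla\Phi_\gamma[f]-\psi\nabla w_\gamma\|^2\le\int_{S_\gamma}|f-\psi\circ\gamma|^2ds .
$$

**Proof.** We expand the square. The first term converges by (2.6).

In the mixed term, (2.7) allows us to replace $\psi\nabla w_\gamma$ by $\nabla(\psi w_\gamma)$. Then
$$
\mathcal L\int\nabla\Phi_\gamma[f]\cdot\nabla(\psi w_\gamma)=\int\psi w_\gamma\,\rho_a*[f]_\gamma-\int\psi w_\gamma\,\rho_\delta*[f]_\gamma .
$$
Since $w_\gamma=1$ on the support of $\rho_a*[f]_\gamma$, the first integral on the right tends to $\int f\,\psi\circ\gamma\,ds$. The second is $O(1/\mathcal L)$ by (2.7), because $|\rho_\delta*[f]_\gamma|\le C\delta^{-2}$.

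It remains to prove
$$
\limsup_{N\to\infty}\mathcal L\int\psi^2|\nabla w_\gamma|^2\le\int_{S_\gamma}(\psi\circ\gamma)^2ds. \tag{2.8}
$$
We use the classical fact that the $r$-neighbourhood of an arc $c$ of length $|c|$ has volume at most $\pi r^2|c|+\frac43\pi r^3$. For polygons this follows by adding one segment at a time, and the general case follows by approximation. Hence the distance $d_c$ to the arc satisfies
$$
\int_{\{2a<d_c<\delta\}}d_c^{-2}\,dx\le2\pi|c|\log(\delta/2a)+C(1+|c|).
$$
Cover the part of the wire within distance one of $\operatorname{supp}\psi$ by finitely many non-overlapping arcs $c_j$. At each point of $\operatorname{supp}\psi\cap\{d_\gamma\le\delta\}$ we have $d_\gamma=d_{c_j}$ for some $j$. Since $\log(\delta/2a)/(2\pi\mathcal L)\to1$, the left side of (2.8) is at most $\sum_j|c_j|\max_{c_j}\psi^2$. Refining the arcs proves (2.8). ∎

### 2.4 Extension of Functions from a Wire

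The next lemma says that the transversal derivatives of an extension can be prescribed freely. It is an instance of the tangential calculus of [BBS97], and we include the short proof.

**Lemma 2.6.** *Let $V$ be Lipschitz and compactly supported on $S_\gamma$. Let $Z\in L^2(S_\gamma;\mathbb R^3)$ satisfy $Z\cdot\gamma'=\partial_sV$. Then $(V,Z)$ lies in the $L^2(S_\gamma)$-closure of*
$$
\{(\psi\circ\gamma,\nabla\psi\circ\gamma):\psi\in C_c^\infty(\mathbb R^3)\}.
$$

**Proof.** Let $(g,F)$ be orthogonal to this set. Let $s_0$ be a Lebesgue point of $F$ in the interior of an edge, at which $\gamma$ is differentiable with $|\gamma'(s_0)|=1$. Take $n\perp\gamma'(s_0)$ and $\zeta(x)=(n\cdot x)\chi(x)$, where $\chi\ge0$ is a bump function with $\chi(0)>0$.

We test with $\psi=\zeta((\cdot-\gamma(s_0))/r)$. Only parameters within distance $Cr$ of $s_0$ contribute, and $r\to0$ yields
$$
F(s_0)\cdot n\int_{\mathbb R}\chi(\tau\gamma'(s_0))\,d\tau=0.
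$$
Thus $F$ is tangential almost everywhere, and
$$
\int g\,\psi\circ\gamma+(F\cdot\gamma')\,\partial_s(\psi\circ\gamma)\,ds=0\qquad\text{for all }\psi\in C_c^\infty(\mathbb R^3).
$$
By Condition 2.1, $V\circ\gamma^{-1}$ is Lipschitz on $\gamma(S_\gamma)$. We extend it to a compactly supported Lipschitz function on $\mathbb R^3$ and insert its mollifications for $\psi$. Their compositions with $\gamma$ converge to $V$ weakly in $H^1(S_\gamma)$. Hence $\int gV+F\cdot Z\,ds=0$, which proves the lemma. ∎

## 3 Homogenization

### 3.1 The Main Idea of the Proof

A wire carrying the charge $V/\mathcal L$ and the current $I/\mathcal L$ creates scalar and vector potentials whose values on the wire are approximately $V$ and $I\gamma'$. The tangential electric field on the wire is therefore approximately $\mathcal TE-\partial_sV-\partial_tI$. Requiring it to vanish gives the last equation in (1.3). This motivates the following definition.

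**Definition 3.1.** Let $\mathcal C\subset\mathcal X$ be the dense subspace on which $V$ and $I$ are regular. For $v=(E,H,V,I)\in\mathcal C$, we set
$$
\mathcal P_Nv=\Big(E-\sum_{\gamma\in\Pi_N}\nabla\Phi_\gamma[V],\ \ H+\sum_{\gamma\in\Pi_N}\operatorname{curl}\Phi_\gamma[I\gamma']\Big).
$$

We will show that $\mathcal P_N$ is asymptotically isometric and, after small corrections, intertwines $A$ and $A_N$. Trotter's argument [Tro58] then gives convergence of the groups. The length $\delta$ is small enough to separate the wires in any fixed ball. At the same time $\log(1/\delta)=o(\mathcal L)$, so almost all the energy of a wire is stored within distance $\delta$ of it.

### 3.2 Estimates for Sums over the Wires

We use the standard formulas for the first two moments of Poisson sums. Where measurability is not evident, probabilities and expectations can be read as outer ones.

Let $\mathcal G_R$ be the event that no point of $B_R$ is within distance $\delta$ of two different wires. For regular $f$, we write
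$$
\mu_N[f]=\mathcal L^{-1}\sum_{\gamma\in\Pi_N}[f]_\gamma,\qquad\mu_N^\circ[f]=\mu_N[f]-\mathbb E\mu_N[f].
$$
Note that $\mathbb E\mu_N[I\gamma']=\kappa\mathcal T^*I$.

**Lemma 3.2.**

*(i) $\mathbb P(\mathcal G_R^c)\le C_R/N$, and $\mathbb E\|1_{W_\delta}F\|^2\le CN\delta^2\|F\|^2$ for deterministic $F\in L^2$.*

*(ii) For regular $f$, $\mathbb E\|\nabla G_\delta*\mu_N^\circ[f]\|^2\le C\log N/N$.*

*(iii) If $0\le Y_N\le Y\in L^1(M)$, then $\mathcal L^{-1}\sum_{\gamma\in\Pi_N}Y_N(\gamma)-\kappa\int Y_N\,dM\to0$ in probability.*

*(iv) For $v\in\mathcal C$, $\|\mathcal P_Nv\|\to\|v\|$ in probability. If $R$ is large enough, depending on $v$, then*
$$
\mathbb E\big[1_{\mathcal G_R}\|1_{W_a}\mathcal P_Nv\|^2\big]\le C/N.
$$

**Proof.** (i) Fix $\gamma$. By (2.2) with $r=\delta$ and by (2.1), the wires meeting $B_{R+1}\cap\{d_\gamma\le2\delta\}$ have measure at most $C\delta\,\ell_{R+3}(\gamma)$. The expected number of pairs violating $\mathcal G_R$ is thus at most $C_RN^2\delta=C_R/N$. Also, (2.2) gives $\mathbb P(x\in W_\delta)\le CN\delta^2$ for every $x$.

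(ii) The expectation equals $N\mathcal L^{-2}\int\|\nabla G_\delta*[f]_\gamma\|^2dM$, so (2.5) applies.

(iii) The wires with $Y\le n$ contribute a variance of at most $N\mathcal L^{-2}n\|Y\|_{L^1}$, which tends to zero. The others contribute a mean of at most $\kappa\int_{\{Y>n\}}Y\,dM$, which is small for large $n$.

(iv) Choose $R$ such that all summands in Definition 3.1 are supported in $B_R$. On $\mathcal G_R$ their supports are disjoint. By Lemma 2.4 and (iii), the sum of their squared norms tends to $\kappa\|V\|_{L^2(\Sigma)}^2+\kappa\|I\|_{L^2(\Sigma)}^2$. The mixed term with $(E,H)$ tends to zero by (i).

On $\mathcal G_R$, the summand belonging to $\gamma$ meets $W_a$ only in $\{d_\gamma\le a\}$. By (2.1) and (2.5), its squared norm there is at most $C\mathcal L^{-2}\ell_{R+1}(\gamma)$. Summing and using (i) for $(E,H)$ gives the last estimate. ∎

### 3.3 Proof of Theorem 1.1

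For a sequence of random fields $u_N\in L^2(\mathbb R^3;\mathbb R^6)$, we define
$$
|u_N|_*=\inf\{c>0:\mathbb P(\|u_N\|>c)\to0\}.
$$
This is a seminorm, possibly infinite, which vanishes exactly when $u_N\to0$ in probability. By Lemma 3.2 (iv), $v\mapsto|u_N-\mathcal P_Nv|_*$ is $1$-Lipschitz on $\mathcal C$. For $u\in\mathcal X$ we can therefore set
$$
D(u_N,u)=\lim_{\mathcal C\ni v\to u}|u_N-\mathcal P_Nv|_* .
$$
Then $D$ is a seminorm on pairs, with $D(u_N,0)=|u_N|_*$ and $D(0,u)=\|u\|$.

**Proposition 3.3.** *For every $u$ in the domain of $A$ and every $\varepsilon>0$, there are $u_N$ in the domain of $A_N$ such that*
$$
D(u_N,u)+D(A_Nu_N,Au)\le\varepsilon .
$$

We postpone the proof and first deduce the main theorem.

**Proof of Theorem 1.1.** Let $g_N\in L^2(\Omega_N;\mathbb R^6)$ and $g\in\mathcal X$ satisfy $D(g_N,g)=0$. For $h>0$, set
$$
v_N=(1-hA_N)^{-1}g_N,\qquad v=(1-hA)^{-1}g.
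$$
Let $u_N$ be the sequence provided by Proposition 3.3 for $v$. Then $|g_N-(1-hA_N)u_N|_*\le(1+h)\varepsilon$. Since the resolvents are contractions, $|v_N-u_N|_*\le(1+h)\varepsilon$. As $\varepsilon$ is arbitrary, $D(v_N,v)=0$. Thus the resolvents, and hence their powers, preserve the relation $D=0$.

For any skew-adjoint operator $S$, the spectral theorem gives
$$
\|e^{tS}z-(1-tS/n)^{-n}z\|\le t\,n^{-1/2}\|Sz\|.
$$
We apply this to $A_N$ and $A$, using $\|A_Nv_N\|\le2\|g_N\|/h$, and let $n\to\infty$. This yields $D(e^{tA_N}v_N,e^{tA}v)=0$. Moreover, $|v_N-g_N|_*=\|v-g\|$, which tends to zero as $h\to0$. By unitarity,
$$
D(e^{tA_N}g_N,e^{tA}g)=0\qquad\text{for all }t\ge0. \tag{3.1}
$$

By Lemma 3.2 (i), we may take $g_N=1_{\Omega_N}(E_0,H_0)$ and $g=(E_0,H_0,0,0)$. Outside $W_\delta$, the map $\mathcal P_N$ returns the first two components of its argument. Hence (3.1) implies the convergence in (1.4) at each fixed time. The convergence is uniform on $[0,T]$, because $e^{tA_N}g_N$ stays at distance $\|v_N-g_N\|$ from the curve $e^{tA_N}v_N$, which is Lipschitz uniformly in $N$.

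Finally, both systems conserve energy. The left side of (1.5) therefore tends to
$$
\|(E_0,H_0)\|^2-\|(E,H)(t)\|^2=\kappa\|V(t)\|^2_{L^2(\Sigma)}+\kappa\|I(t)\|^2_{L^2(\Sigma)}. \qquad∎
$$

### 3.4 Proof of Proposition 3.3

The elements $u$ for which the assertion holds form a subspace which is closed in the graph norm. It suffices to treat the elements $(0,H,0,I)$ and $(E,0,V,0)$ of the core from Section 2.1.

*The magnetic part.* Let $u=(0,H,0,I)$. Then $u,Au\in\mathcal C$. We define
$$
\tilde H_N=H+\sum_{\gamma\in\Pi_N}\operatorname{curl}\Phi_\gamma[I\gamma']+\operatorname{curl}G_\delta*\mu_N^\circ[I\gamma']. \tag{3.2}
$$
Using $\operatorname{curl}\operatorname{curl}=-\Delta+\nabla\operatorname{div}$ and (2.4), we find
$$
\begin{aligned}
\operatorname{curl}\tilde H_N={}&\operatorname{curl}H-\kappa\mathcal T^*I+\sum_{\gamma\in\Pi_N}\nabla\Phi_\gamma[\partial_sI]\\
&+\rho_a*\mu_N[I\gamma']+\kappa(\mathcal T^*I-\rho_\delta*\mathcal T^*I)+\nabla G_\delta*\mu_N^\circ[\partial_sI].
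\end{aligned}\tag{3.3}
$$
In particular, $u_N=(0,1_{\Omega_N}\tilde H_N)$ lies in the domain of $A_N$.

The first line of (3.3) is the electric component of $\mathcal P_NAu$. In the second line, the first term vanishes in $\Omega_N$ and the second tends to zero in $L^2$. The last terms in (3.2) and (3.3) tend to zero by Lemma 3.2 (ii). The restriction to $\Omega_N$ is harmless by Lemma 3.2 (iv). Hence $D(u_N,u)=D(A_Nu_N,Au)=0$.

*The electric part.* Let $u=(E,0,V,0)$, and put
$$
F=\mathcal TE-\partial_sV,\qquad Z=E\circ\gamma-F\gamma'.
$$
Then $Au=(0,-\operatorname{curl}E,0,F)$ and $Z\cdot\gamma'=\partial_sV$. There is a measurable map $\gamma\mapsto\psi_\gamma\in C_c^\infty(\mathbb R^3)$ with finitely many values such that
$$
\int_\Sigma|\psi_\gamma\circ\gamma-V|^2+|\nabla\psi_\gamma\circ\gamma-Z|^2\,ds\,dM\le\varepsilon^2. \tag{3.4}
$$
Indeed, $V$ and $Z$ vanish outside a set of wires of finite measure, and we take $\psi_\gamma=0$ outside this set. Fix a sequence of test functions which approximates every test function in $C^1$ with bounded supports. For each remaining wire, Lemma 2.6 allows us to choose the first member of the sequence with a prescribed small error. If its index exceeds a large number, we replace it by zero. By dominated convergence, this last step costs arbitrarily little.

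Let $\tilde F$ be regular with $\|\tilde F-F\|_{L^2(\Sigma)}\le\varepsilon$. Choose $R$ such that $E$ and all $\psi_\gamma$, $\Phi_\gamma[V]$ and $\Phi_\gamma[\tilde F\gamma']$ are supported in $B_R$. On $\mathcal G_R$ we define
$$
\tilde E_N=E-\sum_{\gamma\in\Pi_N}\big(w_\gamma E+\psi_\gamma\nabla w_\gamma\big), \tag{3.5}
$$
and otherwise $\tilde E_N=0$. This field has compact support and vanishes almost everywhere in $W_{2a}$. With $Y_\gamma=E-\nabla\psi_\gamma$, we have on $\mathcal G_R$
$$
-\operatorname{curl}\tilde E_N=-\operatorname{curl}E+\sum_{\gamma\in\Pi_N}\big(w_\gamma\operatorname{curl}E+\nabla w_\gamma\times Y_\gamma\big). \tag{3.6}
$$
Thus $u_N=(\tilde E_N,0)$ lies in the domain of $A_N$.

The sums of $w_\gamma E$ and of $w_\gamma\operatorname{curl}E$ tend to zero by Lemma 3.2 (i). For the other terms, Lemma 2.5 gives
$$
\limsup_{N\to\infty}\mathcal L\|\psi_\gamma\nabla w_\gamma-\nabla\Phi_\gamma[V]\|^2\le\int_{S_\gamma}|\psi_\gamma\circ\gamma-V|^2ds,
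$$
and, when applied to each component of $Y_\gamma$,
$$
\limsup_{N\to\infty}\mathcal L\|\nabla w_\gamma\times Y_\gamma-\operatorname{curl}\Phi_\gamma[\tilde F\gamma']\|^2\le3\int_{S_\gamma}|Y_\gamma\circ\gamma-\tilde F\gamma'|^2ds .
$$
By (2.5) and (2.7), the quantities under the upper limits are bounded by $C\ell_{R+1}(\gamma)\in L^1(M)$. On $\mathcal G_R$, the contributions of different wires have disjoint supports. Note also that $Y_\gamma\circ\gamma-F\gamma'=Z-\nabla\psi_\gamma\circ\gamma$. Therefore Lemma 3.2 (iii), Fatou's lemma and (3.4) imply
$$
|u_N-\mathcal P_Nu|_*^2\le\kappa\varepsilon^2,\qquad|A_Nu_N-\mathcal P_N(0,-\operatorname{curl}E,0,\tilde F)|_*^2\le12\kappa\varepsilon^2 .
$$
Hence $D(u_N,u)+D(A_Nu_N,Au)\le6\sqrt\kappa\,\varepsilon$. Since $\varepsilon$ is arbitrary, the proof is complete. ∎

## 4 The Error Estimate for Straight Wires

For straight wires, the map $(\gamma,s)\mapsto(\gamma(s),p)$ identifies $\Sigma$ with $\mathbb R^3\times\mathbb S^2$ and the measure $dx\,d\nu$. Let $\pi=\pi_\gamma$ be the orthogonal projection onto the line $\gamma$. Lemma 2.5 is replaced by the following estimate.

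**Lemma 4.1.** *Let $f$ be a Lipschitz function on the line $\gamma$, supported in $B_R$. Then*
$$
\|\nabla\Phi_\gamma[f]-(f\circ\pi)\nabla w_\gamma\|^2\le C\mathcal L^{-2},
$$
*where $C$ depends only on $\kappa$, $R$ and $\|f\|_{W^{1,\infty}}$.*

**Proof.** All fields involved are supported in a cylinder of radius $\delta$ and bounded length. Freezing $f$ at $\pi x$, we get
$$
|\nabla\Phi_\gamma[f]-(f\circ\pi)\nabla\Phi_\gamma[1]|\le\frac C{\mathcal L}\int_0^\delta\frac{\tau\,d\tau}{\max\{\tau,a\}^2}\le C,
$$
which contributes $C\delta^2$.

Let $m_r(d)$ be the mass of $\rho_r$ within distance $d$ of a line through the origin. Then $m_r(d)\le Cd^2/r^2$, and $m_r(d)=1$ for $d\ge r$. By Gauss's theorem,
$$
\nabla\Phi_\gamma[1]=-\frac{m_a(d_\gamma)-m_\delta(d_\gamma)}{d_\gamma\log(1/a)}\nabla d_\gamma,\qquad\text{whereas}\qquad\nabla w_\gamma=-\frac{1_{\{2a<d_\gamma<\delta\}}}{d_\gamma\log(\delta/2a)}\nabla d_\gamma .
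$$
The region $\{d_\gamma\le2a\}$ and the term $m_\delta$ each contribute $C\mathcal L^{-2}$ to the squared norm. The two logarithms differ by $O(\log N)$, which contributes $C\mathcal L^{-3}\log^2N\le C\mathcal L^{-2}$. ∎

**Proof of Theorem 1.2.** Let $u(t)=(E,H,V,I)(t)$. Since $A$ commutes with translations, $E$ and $H$ are smooth. The energy flux $E\times H+\kappa\int VIp\,d\nu$ is bounded by the energy density, so the speed of propagation is at most one. Moreover,
$$
(I\pm V)(t,x,p)=\int_0^tp\cdot E(t-\tau,x\mp\tau p)\,d\tau .
$$
Hence, for $t\le T$, all components of $u$ are smooth in $(t,x)$, uniformly in $p$, and supported in a fixed ball $B_{R-1}$.

For any $v=(E,H,V,I)$ with this smoothness and support, we define on $\mathcal G_R$ the field $\mathcal R_Nv=(\tilde E_N,1_{\Omega_N}\tilde H_N)$ by (3.5) and (3.2), with the explicit choice
$$
\psi_\gamma(x)=V(\pi x,p)+E(\pi x)\cdot(x-\pi x).
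$$
Only the values of $\psi_\gamma$ on $\{d_\gamma\le\delta\}$ matter. The map $\mathcal R_N$ is linear and takes values in the domain of $A_N$. On $\{d_\gamma\le\delta\}$ we have
$$
\psi_\gamma=V\circ\pi+O(\delta),\qquad Y_\gamma=(F\circ\pi)\,p+O(\delta),\qquad F=p\cdot E-p\cdot\nabla_xV .
$$
The expected number of wires meeting $B_R$ is at most $CN$. By Lemma 4.1, (2.7) and Lemma 3.2 (i), the errors in (3.5) and (3.6) therefore have mean square at most $C/N$ on $\mathcal G_R$. The errors in (3.2) and (3.3) are controlled by Lemma 3.2 (ii) and (iv), and by $\|\mathcal T^*I-\rho_\delta*\mathcal T^*I\|\le C\delta$. Altogether,
$$
\mathbb E\Big[1_{\mathcal G_R}\big(\|\mathcal R_Nv-\mathcal P_Nv\|^2+\|A_N\mathcal R_Nv-\mathcal P_NAv\|^2\big)\Big]\le C\frac{\log N}N, \tag{4.1}
$$
uniformly for $v=u(t)$ and $v=Au(t)$, $t\le T$.

On $\mathcal G_R$ we have
$$
(\partial_t-A_N)\mathcal R_Nu=(\mathcal R_N-\mathcal P_N)Au-(A_N\mathcal R_N-\mathcal P_NA)u,
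$$
as well as $\partial_t(\mathcal R_N-\mathcal P_N)u=(\mathcal R_N-\mathcal P_N)Au$ and $\mathcal P_Nu(0)=(E_0,H_0)$. Duhamel's formula and (4.1) give
$$
\mathbb E\Big[1_{\mathcal G_R}\sup_{t\le T}\|(E_N,H_N)(t)-\mathcal P_Nu(t)\|^2\Big]\le C\frac{\log N}N .
$$
Outside $W_\delta$ we have $\mathcal P_Nu=(E,H)$. On $\mathcal G_R^c$, which has probability at most $C/N$, the error in the theorem is bounded by conservation of energy. ∎

## 5 Derivation of the Kinetic Equations

### 5.1 Stationary Wires

Let $(p_s)_{s\in\mathbb R}$ be a stationary process with values in $\mathbb S^2$, and let $X_s=\int_0^sp_\tau\,d\tau$. Suppose that $X$ almost surely satisfies Condition 2.1. The image of $dx\otimes\mathbb P$ under $(x,X)\mapsto x+X$ is invariant under shifts of the parameter.

To count each wire once, we let $M$ be the restriction of this measure to the curves for which the smallest minimizer of $s\mapsto|\gamma(s)|$ lies in $[0,1)$. Shift invariance and Fubini's theorem give
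$$
\int_\Sigma h(\gamma(s+\cdot))\,ds\,dM=\int_{\mathbb R^3}\mathbb E\,h(x+X)\,dx \tag{5.1}
$$
for measurable $h\ge0$. In particular, Condition 2.2 holds with equality.

Solving the last two equations in (1.3) along characteristics, we obtain
$$
I(t,\gamma,s)=\frac12\int_{-t}^t\gamma'(s+\tau)\cdot E(t-|\tau|,\gamma(s+\tau))\,d\tau .
$$
By (5.1), the macroscopic current is
$$
\kappa\mathcal T^*I(t,x)=\frac\kappa2\int_{-t}^t\mathbb E\big[p_0\,\big(p_\tau\cdot E(t-|\tau|,x+X_\tau)\big)\big]\,d\tau. \tag{5.2}
$$
This has the form of Chambers' formula for the current in a metal [Cha52], with the wires in the role of the electron trajectories.

### 5.2 Proof of Theorem 1.3

(i) Condition 2.1 is obvious for $\lambda=0$. Let $\lambda>0$. Seen from a vertex, the countably many earlier segments occupy a null set of directions. Hence the flight is almost surely a simple polygonal line, and thus bi-Lipschitz on bounded intervals.

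The vertices $Q_n$ in either direction form a nondegenerate random walk in $\mathbb R^3$. The standard concentration estimate gives $\mathbb P(|Q_n|\le r)\le Cr^3n^{-3/2}$ for $r\ge1$. The segment starting at $Q_n$ has an independent exponential length, so it meets $B_R$ with probability at most $C_Rn^{-3/2}$. By the Borel–Cantelli lemma, $|X_s|\to\infty$ as $|s|\to\infty$. Thus Condition 2.1 holds.

Since $(-p_{-s})$ has the same law as $(p_s)$, the two halves of the integral in (5.2) agree. Therefore $\mathcal T^*I=\langle pf\rangle$, where
$$
f(t,x,p)=\int_0^t\mathbb E\big[p_{-\tau}\cdot E(t-\tau,x+X_{-\tau})\,\big|\,p_0=p\big]\,d\tau .
$$
The Markov process $\tau\mapsto(x+X_{-\tau},p_{-\tau})$ has the generator $h\mapsto-p\cdot\nabla_xh+\lambda(\langle h\rangle-h)$. Hence the definition of $f$ is Duhamel's formula for the kinetic equation in (1.6).

(ii) System (1.6) generates a contraction semigroup, with the energy identity
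$$
\frac12\frac d{dt}\int|E|^2+|H|^2+\kappa\langle f^2\rangle\,dx=-\kappa\lambda\int\big\langle(f-\langle f\rangle)^2\big\rangle\,dx. \tag{5.3}
$$
After a Fourier transform in $x$, we obtain for each $k\ne0$ a contraction semigroup on $\mathbb C^6\times L^2(\mathbb S^2)$. Its generator differs by an operator of finite rank from $\operatorname{diag}(-\lambda,-\lambda-ik\cdot p)$, whose semigroup has norm $e^{-\lambda t}$. It is therefore quasi-compact.

A quasi-compact semigroup splits into a finite-dimensional part and an exponentially decaying part [EN00, Section V.3]. For contractions on a Hilbert space, it follows that every orbit orthogonal to the eigenvectors with imaginary eigenvalues tends to zero.

Let $(\hat E,\hat H,\hat f)$ be an eigenvector with eigenvalue $i\omega$, $\omega\in\mathbb R$. Its dissipation vanishes, so $\hat f$ is a constant $c$. The kinetic equation reads $i\omega c+i(k\cdot p)c=p\cdot\hat E$. Thus $\omega c=0$ and $\hat E=ikc$. Maxwell's equations then give $k\times\hat H=0$, so both $\hat E$ and $\hat H$ are parallel to $k$.

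Divergence free data with $f=0$ are orthogonal to all such vectors. Their orbits tend to zero for almost every $k$, and dominated convergence proves (ii).

(iii) Set $f^\sigma=\lambda^{-1}p\cdot E^\sigma$. Then $\langle f^\sigma\rangle=0$ and $\kappa\langle pf^\sigma\rangle=\sigma E^\sigma$. Hence $(E^\sigma,H^\sigma,f^\sigma)$ solves (1.6) up to the source $\lambda^{-1}(\partial_t+p\cdot\nabla_x)(p\cdot E^\sigma)$ in the kinetic equation and the initial error $\lambda^{-1}p\cdot E_0$. In the norm of (5.3), both are bounded by $C\sqrt\kappa/\lambda\le C\lambda^{-1/2}$. The assertion follows from Duhamel's formula. ∎

## 6 Conclusions

We have identified the homogenized Maxwell system for Poisson systems of thin perfect conductors with arbitrary locally bi-Lipschitz shape. The energy missing from the macroscopic fields is carried by waves guided along the wires. For straight wires, these waves behave like the particles of a collisionless plasma. Random kinks randomize their direction and lead to a Boltzmann equation and to Ohm's law.

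The limit $N\to\infty$ is taken on bounded time intervals, before the limits in Theorem 1.3 (ii) and (iii). We have proved a rate only for straight wires. Finally, although a single wire may be a network, different wires do not touch in a given ball with probability tending to one. In a mechanically stable tangle, contacts between different wires are frequent and their positions are correlated. Finding the effective equations in that situation remains open.
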